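\documentclass[11pt, letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[total={6.5in,9in}]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hr}{\overline{H}}

\title{Fibering geometries and the $\ell^p$ Cheeger--Gromov problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Cheeger and Gromov, an infinite amenable normal subgroup
forces the reduced $\ell^2$-cohomology of a group to vanish.
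We show that the $\ell^p$ analogue is false, even for abelian normal subgroups:
the lattice $\Z^2 \rtimes \SL(2,\Z)$ of the geometry $\mathbb{F}^4$
has nonzero reduced $\ell^p$-cohomology in degree $2$ for $3 < p < 2+\sqrt2$.
We also show that the analogue is true when the normal subgroup is torsion-free
abelian of finite rank and the monodromy is amenable.
This answers Gromov's vanishing question, in all degrees, for polycyclic groups
and for elementary amenable groups of type $FP_\infty$.
\end{abstract}

\tableofcontents

\section{Introduction}

By the theorem of Cheeger and Gromov \cite{cg},
a group with an infinite amenable normal subgroup has no reduced
$\ell^2$-cohomology in any degree.
Replacing $2$ by another exponent leads to the following invariants.

\begin{defn}[\textbf{Reduced $L^p$-cohomology}, following {\cite[Ch.~8]{gromov}} and \cite{br}] ~
\begin{enumerate}[(i)]
    \item Let $G$ be a unimodular, second countable, locally compact group,
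        acting on $L^p(G)$ by right translations. Give the continuous equivariant
        cochains $G^{k+1} \to L^p(G)$ the topology of compact convergence.
        Then $\Hr^k_p(G)$ is the space of cocycles modulo the closure of the coboundaries.
    \item If a discrete group $\Gamma$ acts freely and cocompactly on a contractible
        cell complex, then $\Hr^k_p(\Gamma)$ can equivalently be computed from the
        $p$-summable cellular cochains of that complex.
\end{enumerate}
\end{defn}

Throughout, $1 < p < \infty$. We use one general fact, due to Bourdon and R\'emy
\cite[Thm.~1.1]{br}: a quasi-isometry between two such groups $G$ induces isomorphisms
of the spaces $\Hr^k_p$. In particular, a compactly generated group has the same
$\Hr^k_p$ as its finite index subgroups and its cocompact lattices.

Does the Cheeger--Gromov theorem hold for $p \neq 2$?
For amenable groups this is a question of Gromov \cite[\S 8.A$_1$]{gromov}.
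Vanishing in all degrees is known for groups of finite type with infinite center
and for groups of polynomial growth \cite{gromov, kappos}.
Beyond such nearly central situations, the results we know of concern degree $1$,
where they include polycyclic groups \cite{tessera} and solvable groups of finite rank \cite{ct}.
Two obstacles separate these results from the general problem:
\begin{enumerate}
    \item The proof for $p=2$ counts von Neumann dimensions,
        and no comparable count detects the vanishing of a subquotient of $\ell^p$.
    \item A central element moves every point a bounded distance, so it acts trivially
        on cohomology. An element of an abelian normal subgroup need not do either.
\end{enumerate}

Our guiding examples come from Geng's classification of the $5$-dimensional Thurston
geometries \cite{geng}. There, a homogeneous space is broken up along an invariant
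fiber bundle structure, and number theory decides which monodromies are compatible
with a lattice. Our arguments also involve a fibering and its monodromy. Two geometries singled out
in \cite{geng} fall on opposite sides of the problem.
The first is $\mathbb{F}^4 = \R^2 \rtimes \SL(2,\R)/\operatorname{SO}(2)$,
which has lattices but no cocompact ones \cite{filipk}.

\begin{thm}[\textbf{Failure of the $\ell^p$ Cheeger--Gromov theorem}] \label{thm:nonvanishing}
    If $3 < p < 2+\sqrt2$, then
    \[ \Hr^2_p\bigl(\Z^2 \rtimes \SL(2,\Z)\bigr) \neq 0 . \]
\end{thm}

The second is $\R^3 \rtimes \{xyz=1\}^0$, whose lattices come from Dirichlet's
unit theorem. It is the model for the following result.

\begin{thm}[\textbf{Vanishing for amenable monodromy}] \label{thm:vanishing}
    Let $\Gamma$ be a finitely generated group, and let $A \neq 1$ be a torsion-free
    abelian normal subgroup of finite rank. If the image of $\Gamma$ in
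    $\operatorname{Aut} A$ is amenable, then $\Hr^k_p(\Gamma) = 0$ for all $k$
    and all $1 < p < \infty$.
\end{thm}

\begin{cor}[\textbf{Gromov's question in finite rank}] \label{cor:amenable}
    The reduced $\ell^p$-cohomology of an infinite group $\Gamma$ vanishes,
    in all degrees and for all $1<p<\infty$, in each of the following cases.
    \begin{enumerate}[(i)]
        \item $\Gamma$ is finitely generated and has a finite index subgroup that is
            torsion-free and solvable of finite rank.
        \item $\Gamma$ is virtually polycyclic.
        \item $\Gamma$ is elementary amenable and of type $FP_\infty$.
    \end{enumerate}
\end{cor}

The group in Theorem \ref{thm:nonvanishing} is not amenable,
and we do not settle Gromov's question for arbitrary amenable groups.
Case (iii) does cover every amenable group of type $FP_\infty$ known to us.

\paragraph{Roadmap.}
Section \ref{sec:examples} collects examples and Section \ref{sec:method}
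describes the strategy. Section \ref{sec:non} proves Theorem \ref{thm:nonvanishing};
Section \ref{sec:van} proves Theorem \ref{thm:vanishing} and its corollary;
and Section \ref{sec:related} discusses earlier work and the sources of our tools.

\section{Salient examples} \label{sec:examples}

\subsection{New phenomena}

\paragraph{One fiber, two answers.}
    Consider $\Z^2 \rtimes H$ with $H \leq \SL(2,\Z)$.
    For $H$ infinite cyclic, the reduced $\ell^p$-cohomology vanishes for every $p$.
    For $H$ of finite index, it vanishes at $p=2$ but not at $p = 3.2$.

\paragraph{Counterexamples in every degree above one.}
    The proof of Theorem \ref{thm:nonvanishing} produces an $\ell^p$ cocycle and
    an $\ell^{p/(p-1)}$ cycle with nonzero pairing.
    The Cayley tree of the free group $F_2$ has such a pair in degree $1$:
    the indicator function of an edge, and the unit flow through that edge
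    that splits evenly at each vertex.
    Taking cross products shows that $(\Z^2 \rtimes \SL(2,\Z)) \times F_2^{\,j}$
    has $\Hr^{2+j}_p \neq 0$ for the same $p$.

\subsection{Examples that highlight tools}

\paragraph{Solvable geometries via units.}
    Let $K$ be a totally real cubic field. Multiplication by a unit of $K$ scales
    the three axes of $K \otimes \R$ by factors whose absolute values have product $1$,
    so it cannot contract all three. This is the only property of the monodromy of
    $\mathcal{O}_K \rtimes \mathcal{O}_K^\times$ that our proof needs.
    Corollary \ref{cor:amenable}(ii) applies equally to the lattices of all the
    solvable Lie group geometries in \cite[Thm.~1.2]{geng}.

\paragraph{A fiber that is not a real vector space.}
    The monodromy of $\Z[1/2] \rtimes \Z$ does contract $\R$.
    The correct fiber in this case is $\R \times \Q_2$, which it does not contract.

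\subsection{Examples that remain undecided}

The cocompact lattices of $T^1\mathbb{E}^{1,2}$, another geometry in \cite{geng},
have a normal $\Z^3$ with Fuchsian monodromy, so neither theorem applies to them.
We also do not determine $\Hr^2_p(\Z^2 \rtimes \SL(2,\Z))$ for general $p$
outside the stated interval.

\section{Overview of method} \label{sec:method}

This section is motivation only. Suppose a space fibers with fiber $\R^n$,
and consider forms that oscillate along the fibers with frequency $\xi$.
Each point of the base gives $\xi$ a length. Where that length is bounded below,
the fiber direction supplies a bounded contracting homotopy.
Cohomology can therefore come only from frequencies that the monodromy
makes arbitrarily short, and the problem divides into two cases.

\begin{center}
\begin{tabular}{l|l|l}
    Monodromy & Frequencies that can be contracted & Outcome \\
    \hline
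    \rule{0pt}{13pt}Units of a number field & At most a union of hyperplanes
        & Vanishing (Section \ref{sec:van}) \\
    $\SL(2,\Z)$ & All those of irrational slope & A nonzero class (Section \ref{sec:non})
\end{tabular}
\end{center}

In the first case, convolution along the fibers removes the exceptional frequencies.
In the second, we build a cycle by sending each plane wave along the ray of the Farey
tree that its slope determines. Slopes very close to a rational number linger in a
cusp of the modular surface, and would make the norm of the cycle infinite.
We stop those waves and divide each among many vertices, which lowers its
$\ell^{p/(p-1)}$ norm. Balancing the two costs gives the exponent $2+\sqrt2$.

\section{Non-vanishing over the Farey tree} \label{sec:non}

Fix $3 < p < 2+\sqrt2$ and put
\[ r = \frac{p}{p-1}, \qquad s = r-1, \qquad \gamma = \sqrt2 - 1 . \]
Then $\gamma < s < 1/2$. Since $\gamma^2 + 2\gamma = 1$, we have
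\begin{equation} \label{eq:exponents}
    3s - \gamma(1-s) > 1 \qquad\text{and}\qquad (2+\gamma)s > 1 .
\end{equation}
The letter $C$ denotes constants that depend only on $p$ and on choices fixed once and for all.

\subsection{The complex and the cocycle}

The \emph{Farey tree} $T$ has an edge $\{\pm u, \pm v\}$ for each basis $u,v$ of $\Z^2$.
The endpoints of that edge are the vertices $\{\pm u, \pm v, \pm(u+v)\}$ and
$\{\pm u, \pm v, \pm(u-v)\}$.
An edge determines a grid of lattice parallelograms of area $1$ in $\R^2$.
A vertex determines a triangulation of $\R^2$ by lattice triangles of area $1/2$,
which refines the grids of the three incident edges.

Give $X = \R^2 \times T$ the following cell structure. Over a vertex, use its
triangulation. Over an edge, use the product of its grid with that edge.
If $F \leq \SL(2,\Z)$ is torsion-free of finite index, then $\Z^2 \rtimes F$ acts
freely and cocompactly on the contractible complex $X$.
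So we may compute with the $\ell^p$ cochains of $X$.

Let $D = [0,1]^2$. Define a $2$-cochain $\omega$ by
\[ \omega(\Delta \times z) = \operatorname{area}(\Delta \cap D) \]
on each positively oriented triangle $\Delta$ over a vertex $z$,
and by $\omega = 0$ on the $2$-cells over edges.

\begin{lemma}[\textbf{The cocycle}] \label{lem:cocycle}
    The cochain $\omega$ is a $p$-summable cocycle.
\end{lemma}
\begin{proof}
    A $3$-cell is the product of a parallelogram $P$ with an edge. Its two ends each
    contribute $\operatorname{area}(P \cap D)$ to $\delta\omega$, with opposite signs.
    So $\delta\omega = 0$.

    Let $\ell_z$ be the Euclidean length of the longest vector in the vertex $z$.
    A triangle over $z$ lies in a strip of width $1/\ell_z$, so $\omega \leq \sqrt2/\ell_z$
    on it. The values of $\omega$ over $z$ add up to $1$, so their $p$-th powers add up
    to at most $C\ell_z^{1-p}$.
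    A primitive vector $w$ is a longest vector of boundedly many vertices, because boundedly
    many $u \in \Z^2$ satisfy $\det(u,w) = \pm1$ and $|u| \leq |w|$. Hence
    \[ \|\omega\|_p^p \leq C \sum_{w \in \Z^2 \setminus 0} |w|^{1-p}, \]
    which is finite for $p > 3$.
\end{proof}

An $r$-summable cycle pairs continuously with $\ell^p$ cochains and annihilates
coboundaries. To prove Theorem \ref{thm:nonvanishing}, it therefore suffices to find an
$r$-summable $2$-cycle $c$ with $\langle \omega, c \rangle \neq 0$.

\subsection{Cycles from families of functions}

Identify a reduced fraction $w = a/q \in [0,1]$ with the vector $(a,q)$, and write $q(w) = q$.
A \emph{Farey interval} is an interval $J \subseteq [0,1]$ whose endpoints $u,v$
form a basis of $\Z^2$. Write $q_J \leq Q_J$ for the two denominators, and call the endpoint
with denominator $q_J$ the \emph{small endpoint}. (For $J_0 = [0,1]$, choose either one.)
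We use three standard facts.
\begin{itemize}
    \item The length of $J$ is $|J| = 1/(q_JQ_J)$.
    \item The fraction $u+v$ divides $J$ into two \emph{children} $J'$ and $J''$, with
        $Q_{J'} = Q_{J''} = q_J + Q_J$. Every Farey interval descends from $J_0$.
    \item Among the Farey intervals on one side of a given small endpoint $w$,
        the numbers $Q_J$ are distinct and congruent modulo $q(w)$.
        So the $k$-th smallest is at least $k\,q(w)$.
\end{itemize}
Each $J$ is an edge of $T$. Orient it toward the vertex $z(J)$ that it shares with
its children, and let $z_0$ be the initial vertex of $J_0$.

For a smooth function $f$ on $\R^2$, put
$\|\nabla_J f\|_r = \|\partial_u f\|_r + \|\partial_v f\|_r$.
Let $[f]_J$ be the step function that equals the mean of $f$ on each parallelogram of
the grid of $J$. We also regard $[f]_J$ as a $2$-chain, in that grid or in either
triangulation refining it. Then
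\begin{equation} \label{eq:poincare}
    \bigl\| \partial [f]_J \bigr\|_{\ell^r} + \bigl\| [f]_J - f \bigr\|_{L^r}
        \leq C \|\nabla_J f\|_r .
\end{equation}
For the square grid this is the Poincar\'e inequality on squares and on pairs of
adjacent squares. An area-preserving linear map reduces every other grid to that one,
so $C$ does not depend on $J$.

\begin{lemma}[\textbf{Assembling a cycle}] \label{lem:assemble}
    Let $f^J \in L^r(\R^2)$ be smooth functions, one for each Farey interval, such that
    \begin{equation} \label{eq:energy}
        \sum_J \Bigl( \|\nabla_J f^J\|_r^r + \|f^J - f^{J'} - f^{J''}\|_r^r \Bigr) < \infty .
    \end{equation}
    Put $\psi_J = [f^J]_J$ and $\sigma_J = \psi_J - \psi_{J'} - \psi_{J''}$. Then
    \[ c = -\,\psi_{J_0} \times z_0 + \sum_J \sigma_J \times z(J)
        + \sum_J (\partial \psi_J) \times J \]
    is an $r$-summable $2$-cycle in $X$.
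\end{lemma}
\begin{proof}
    The boundary of $(\partial\psi_J) \times J$ is $\partial\psi_J$ over the initial vertex
    of $J$ and $-\partial\psi_J$ over $z(J)$. So the part of $\partial c$ over $z(J)$ is
    $\partial\sigma_J - \partial\psi_J + \partial\psi_{J'} + \partial\psi_{J''} = 0$,
    and the two terms over $z_0$ cancel.

    Triangles have area $1/2$, so the $\ell^r$ norm of the chain $\sigma_J$ is a constant
    multiple of its $L^r$ norm. By \eqref{eq:poincare}, the latter is at most
    \[ \|f^J - f^{J'} - f^{J''}\|_r + C\bigl( \|\nabla_J f^J\|_r
        + \|\nabla_{J'} f^{J'}\|_r + \|\nabla_{J''} f^{J''}\|_r \bigr). \]
    Inequality \eqref{eq:poincare} also bounds $\partial\psi_J$, and
    $\|\psi_{J_0}\|_r \leq \|f^{J_0}\|_r$. So \eqref{eq:energy} gives summability.
\end{proof}

\subsection{Plane waves}

Fix $g \in C_c^\infty(\R)$ with $\int g = 0$ and $g = 1$ on $[-3,3]$.
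For $b \in [0,1]$ put $\xi_b(x) = x_1 - bx_2$, so that
$\xi_b(w) = q(w)(w-b)$ for a fraction $w$. For an interval $H \subseteq [0,1]$, define
\[ W_H(x) = \int_H g(\xi_b(x))\,db . \]

\begin{lemma}[\textbf{Norms of wave packets}] \label{lem:waves}
    If $J \subseteq H$ are Farey intervals, then
    \[ \|W_H\|_r^r \leq C|H|^s \qquad\text{and}\qquad
        \|\nabla_J W_H\|_r^r \leq C\,(Q_J|H|)^r\,|H|^s . \]
\end{lemma}
\begin{proof}
    Let $h$ be $g$ or $g'$. It has a compactly supported primitive $h_1$.
    For any interval $I = [b_0,b_1]$ and $x_2 \neq 0$,
    \[ W^h_I(x) := \int_I h(\xi_b(x))\,db
        = \frac{h_1(x_1 - b_0x_2) - h_1(x_1 - b_1x_2)}{x_2} . \]
    The two expressions show that the $L^r$ norm of $W^h_I$ in the variable $x_1$ is at most
    $C\min(|I|, 1/|x_2|)$. Integrating in $x_2$ gives $\|W_I^h\|_r^r \leq C|I|^s$.
    The case $h=g$ is the first claim.

    Now let $H = [b_0,b_1]$, and let $w$ be an endpoint of $J$.
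    Since $\xi_b(w) = \xi_{b_0}(w) - q(w)(b-b_0)$,
    \[ \partial_w W_H = \int_H \xi_b(w)\, g'(\xi_b(\cdot))\,db
        = \xi_{b_0}(w)\, W^{g'}_H - q(w) \int_H W^{g'}_{[t,b_1]}\,dt . \]
    Both $|\xi_{b_0}(w)|$ and $q(w)|H|$ are at most $Q_J|H|$, which gives the second claim.
\end{proof}

\subsection{Holes at the cusps}

Choose $K \geq 2$ so large that $\sum_{q \geq 1} 2(q+1)/(Kq^{2+\gamma}) \leq 1/2$.
Call a Farey interval $J$ \emph{thin} if $Q_J > Kq_J^{1+\gamma}$.
A \emph{hole} is a thin interval that lies in no larger thin interval.
An interval is \emph{regular} if it lies in no thin interval.
Thus $J_0$ is regular, and each child of a regular interval is regular or is a hole.

A hole $H$ has $Q_H > 2q_H$, so it has the same small endpoint as its parent.
The parent is not thin, so
\begin{equation} \label{eq:hole}
    Kq_H^{1+\gamma} < Q_H \leq 2Kq_H^{1+\gamma} .
\end{equation}
Holes have disjoint interiors. Hence at most $2(q+1)$ of them have $q_H = q$,
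and by the choice of $K$,
\begin{equation} \label{eq:measure}
    \sum_{\text{holes } H} |H| \leq 1/2 .
\end{equation}

\begin{lemma}[\textbf{Dissipating a wave}] \label{lem:dissipate}
    Let $H$ be a hole, and write $q = q_H$, $Q = Q_H$, and $L = qQ = 1/|H|$.
    There is a finitely supported function $\theta \geq 0$ on the Farey intervals
    $J \subseteq H$, with $\theta(H) = 1$, such that when $q \geq 8$,
    \[ \sum_{J \subseteq H} \Bigl( \bigl(\theta(J)\,Q_J|H|\bigr)^r
        + \bigl|\theta(J) - \theta(J') - \theta(J'')\bigr|^r \Bigr)
        \leq C\bigl( Qq^{-1-r} + L^{-s}\log L \bigr) . \]
\end{lemma}
\begin{proof}
    Let $u$ be the small endpoint of $H$ and $v$ the other one. Every fraction in $H$
    other than $u$ has the form $iu + jv$ with $i \geq 0$ and $j \geq 1$, and its denominator
    is $iq + jQ$. So at most $(x/q)(x/Q) = x^2/L$ of them have denominator at most $x$.
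    Let $\mathcal{W}$ be the set of those with denominator at most $L$.
    Summing over dyadic ranges, and using $r<2$, gives
    \begin{equation} \label{eq:counts}
        \sum_{w \in \mathcal{W}} q(w)^{-2} \leq \frac{C\log L}{L}, \qquad
        \sum_{w \in \mathcal{W}} q(w)^{-r} \leq CL^{-s} .
    \end{equation}
    Put $M = C_1 \log L$ and
    \[ B = \Bigl\{ b \in H \;:\; |b-u| \geq \tfrac14|H|, \quad
        |b-w| \geq \frac{1}{Mq(w)^2} \text{ for all } w \in \mathcal{W} \Bigr\} . \]
    By \eqref{eq:counts}, a large enough constant $C_1$ ensures $M \geq 1$ and $|B| \geq |H|/2$.
    Define
    \[ \theta(J) = \frac{|J \cap B|}{|B|} \quad\text{if } Q_J \leq L,
        \qquad \theta(J) = 0 \quad\text{otherwise.} \]
    This is finitely supported, $\theta(H) = 1$, and $\theta(J) \leq 2|J|/|H|$.

    Suppose $\theta(J) > 0$, and let $w$ be the small endpoint of $J$.
    Then $J$ meets $B$, so one of the following holds.
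    \begin{enumerate}[(a)]
        \item $w = u$ and $|J| \geq |H|/4$. Then $Q_J \leq 4Q$,
            and there are at most $4Q/q$ such intervals.
        \item $w \in \mathcal{W}$ and $|J| \geq 1/(Mq_J^2)$. Then $Q_J \leq Mq_J$,
            and there are at most $2M$ such intervals for each $w$.
    \end{enumerate}
    Since $\theta(J)Q_J|H| \leq 2Q_J|J| = 2/q_J$, it follows from \eqref{eq:counts} that
    \[ \sum_J \bigl(\theta(J)\,Q_J|H|\bigr)^r \leq C\bigl( Qq^{-1-r} + ML^{-s} \bigr) . \]

    Call $J$ \emph{terminal} if $Q_J \leq L < q_J + Q_J$.
    The difference $\theta(J) - \theta(J') - \theta(J'')$ equals $\theta(J)$ for terminal $J$,
    and is zero for all other $J$. A terminal $J$ has $Q_J > L/2$.
    When $q \geq 8$ this excludes (a), and then (b) gives
    \[ \theta(J) \leq \frac{2L}{q_JQ_J} \leq \frac{2LM}{Q_J^2} \leq \frac{8M}{L} . \]
    Terminal intervals have disjoint interiors, so their values of $\theta$ add up to at most $1$.
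    The $r$-th powers of those values therefore add up to at most $(8M/L)^s \leq CL^{-s}\log L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonvanishing}}

Let $\theta_H$ be the function that Lemma \ref{lem:dissipate} gives for the hole $H$. Define
\[ f^J = \begin{cases}
    W_J & \text{if $J$ is regular,} \\
    \theta_H(J)\, W_H & \text{if $J$ lies in the hole $H$.}
\end{cases} \]
In particular, $f^H = W_H$ for every hole.

\paragraph{The cycle is summable.}
We check \eqref{eq:energy}. If $J$ is regular, then $f^J = f^{J'} + f^{J''}$,
and Lemma \ref{lem:waves} bounds $\|\nabla_J f^J\|_r^r$ by $Cq_J^{-r}|J|^s$.
On one side of a small endpoint with denominator $q$, there are at most $Kq^\gamma$
regular intervals, and the $k$-th has length at most $1/(kq^2)$.
So the regular intervals contribute at most
\[ C \sum_{q \geq 1} q \cdot q^{-r} \sum_{k \leq Kq^\gamma} (kq^2)^{-s}
    \leq C \sum_{q \geq 1} q^{-3s + \gamma(1-s)} . \]

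The finitely many holes with $q_H < 8$ contribute a finite amount.
For any other hole, Lemmas \ref{lem:waves} and \ref{lem:dissipate} bound the contribution
of the intervals inside it by $CL^{-s}(Qq^{-1-r} + L^{-s}\log L)$.
By \eqref{eq:hole}, $Q$ and $L$ are comparable to $q^{1+\gamma}$ and $q^{2+\gamma}$.
There are at most $2(q+1)$ holes for each $q$, so the total is at most
\[ C \sum_{q \geq 8} \Bigl( q^{-3s+\gamma(1-s)} + q^{1 - 2(2+\gamma)s} \log q \Bigr) . \]
All of these series converge by \eqref{eq:exponents}.
Lemma \ref{lem:assemble} now gives an $r$-summable cycle $c$.

\paragraph{The pairing is nonzero.}
The pairing converges absolutely by H\"older's inequality, and
\[ \langle \omega, c \rangle = -\int_D \psi_{J_0} + \sum_J \int_D \sigma_J . \]
For a hole $H$, the sum $\sum_{J \subseteq H} \sigma_J$ is finite and telescopes to $\psi_H$.
Let $\mathcal{R}_n$ be the set of regular intervals $n$ generations below $J_0$.
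Sum over the regular intervals of generation less than $n$, and over all intervals inside
holes of generation at most $n$. The sum telescopes, and we obtain
\[ \langle \omega, c \rangle
    = -\lim_{n \to \infty} \sum_{J \in \mathcal{R}_n} \int_D \psi_J . \]

Let $J$ be regular with endpoints $u,v$, and let $b \in J$.
Then $|\xi_b| \leq 1$ on $D$, and $|\xi_b(u)|, |\xi_b(v)| \leq Q_J|J| \leq 1$.
So $|\xi_b| \leq 3$ on every parallelogram of the grid of $J$ that meets $D$.
On those parallelograms $W_J = |J|$, whence $\int_D \psi_J = |J|$.
The intervals in $\mathcal{R}_n$ and the holes of generation at most $n$ tile $[0,1]$.
By \eqref{eq:measure},
\[ \langle \omega, c \rangle = -\Bigl( 1 - \sum_{\text{holes } H} |H| \Bigr) \leq -\frac12 . \]
Thus $\omega$ is not a limit of coboundaries. \qed

\section{Vanishing for amenable monodromy} \label{sec:van}

\subsection{A locally compact fibering}

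\begin{lemma}[\textbf{Completing the fiber}] \label{lem:envelope}
    Under the hypotheses of Theorem \ref{thm:vanishing}, a finite index subgroup of $\Gamma$
    is a cocompact lattice in a second countable locally compact group $G$
    with the following properties.
    \begin{enumerate}[(i)]
        \item $G$ has an open normal subgroup $V = \prod_{v \in S} K_v$,
            a nonempty finite product of local fields.
        \item Conjugation by $g \in G$ multiplies $K_v$ by a scalar $\chi_v(g)$,
            and $\max_v |\chi_v(g)|_v \geq 1$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    By the Tits alternative, the image of $\Gamma$ in $\operatorname{GL}(A \otimes \Q)$ is
    virtually solvable. By the Lie--Kolchin theorem, after passing to a finite index subgroup
    containing $A$, we may assume that $[\Gamma,\Gamma]$ acts unipotently.
    Let $U \subseteq A \otimes \Q$ be a minimal nonzero invariant subspace.
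    The vectors in $U$ fixed by $[\Gamma,\Gamma]$ form a nonzero invariant subspace,
    so $\Gamma$ acts on $U$ irreducibly through an abelian group.
    The $\Q$-algebra generated by this action is then a number field $K$, the space $U$ is
    a line over $K$, and $\Gamma$ acts by a character $\chi \colon \Gamma \to K^\times$.
    Replace $A$ by the normal closure of one nonzero element of $A \cap U$.
    This identifies $A$ with the ring $R = \Z[\chi(\Gamma)]$, and $R \otimes \Q = K$.

    Let $S$ consist of the archimedean places of $K$ and the finite places where some
    $\chi(\gamma)$ is not a unit. It is finite since $\Gamma$ is finitely generated.
    Any ring between $\mathcal{O}_K$ and $K$ is the intersection of the valuation rings
    containing it, so $\mathcal{O}_K R$ is the ring $\mathcal{O}_S$ of $S$-integers.
    Some integer $m \geq 1$ has $m\mathcal{O}_K \subseteq R$, so
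    $m\mathcal{O}_S \subseteq R \subseteq \mathcal{O}_S$.
    Hence $R$ has finite index in $\mathcal{O}_S$, which is a cocompact lattice in
    $V = \prod_{v \in S} K_v$.

    Let $\Gamma$ act on $V$ through $\chi$. The subgroup $A$ acts trivially,
    so $N = \{(-a,a) : a \in A\}$ is a discrete normal subgroup of $V \rtimes \Gamma$.
    Put $G = (V \rtimes \Gamma)/N$. It contains $V$ as an open normal subgroup,
    with $G = V\Gamma$ and $V \cap \Gamma = A$. So $\Gamma$ is a cocompact lattice.
    Finally, the product formula gives $\prod_{v \in S} |\chi(\gamma)|_v = 1$,
    which implies (ii).
\end{proof}

\subsection{Removing the short frequencies}

\begin{lemma}[\textbf{A spectral gap along the fiber}] \label{lem:gap}
    Let $V$ be an open abelian normal subgroup of a locally compact group $G$, and let $\rho$
    be a continuous isometric representation of $G$ on a Banach space $E$.
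    Suppose $\|\rho(\mu)\| < 1$ for some compactly supported probability measure $\mu$ on $V$.
    Then every continuous cocycle of $G$ with values in $E$ is a coboundary.
\end{lemma}
\begin{proof}
    Let $B^a$ be the space of continuous $V$-equivariant maps $G^{a+1} \to E$, with the usual
    differential. For $u \in V$, put
    \[ (h_u f)(g_0, \dots, g_{a-1})
        = \sum_i (-1)^i f(g_0, \dots, g_i, ug_i, \dots, ug_{a-1}) . \]
    Since $V$ is abelian, $h_u$ maps $B^a$ to $B^{a-1}$, and $dh_u + h_ud = \rho(u) - 1$.
    Integrating against $\mu$ shows that the invertible chain map $\rho(\mu) - 1$ is
    null-homotopic. So $B^\bullet$ is exact in all degrees, including degree $0$.

    Now consider the double complex $B^{a,b}$ of continuous $G$-equivariant maps
    \[ G^{a+1} \times (G/V)^{b+1} \to E . \]
    The group $G/V$ is discrete and acts freely on $(G/V)^{b+1}$. So for fixed $b$ we have
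    a product of copies of $B^\bullet$, which is exact.
    For fixed $a$, inserting $g_0V$ as an argument shows that $B^{a,\bullet}$ resolves
    the space of continuous $a$-cochains of $G$.
    The total complex is thus exact and computes the continuous cohomology of $G$.
\end{proof}

\begin{prop} \label{prop:lc}
    If $G$ is as in Lemma \ref{lem:envelope}, then $\Hr^k_p(G) = 0$ for all $k$
    and all $1<p<\infty$.
\end{prop}
\begin{proof}
    The group $G$ is unimodular because it contains a lattice.
    Write $\rho$ for right translation on $L^p(G)$. For a finite measure $\nu$ on $V$, put
    $(\lambda(\nu)f)(x) = \int f(yx)\,d\nu(y)$. This operator commutes with $\rho$.
    The space $L^p(G)$ is the $\ell^p$ sum of the spaces $L^p(Vg)$, and
    \begin{equation} \label{eq:leftright}
        \rho(\nu) = \lambda(\chi(g)_*\nu) \quad\text{on } L^p(Vg),
    \end{equation}
    where $\chi(g)$ denotes multiplication by $(\chi_v(g))_v$.

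    \emph{Approximating the identity.}
    For each $v \in S$, choose $t_v \in K_v$ with $|t_v|_v > 1$. Also choose a
    Schwartz--Bruhat function $\kappa_v$ on $K_v$ whose Fourier transform has compact support
    and equals $1$ near $0$. For $n \in \Z$, let $\kappa_{v,n}$ be the density obtained by
    pushing $\kappa_v$ forward under multiplication by $t_v^n$. Its $L^1$ norm is independent of $n$.

    As $n \to +\infty$, the densities $\kappa_{v,-n}$ form an approximate identity, so
    $\lambda(\kappa_{v,-n}) \to 1$ strongly. Since $p>1$, we also have
    $\|\kappa_{v,n}\|_p \to 0$. Young's inequality, applied to compactly supported continuous
    functions, then gives $\lambda(\kappa_{v,n}) \to 0$ strongly. Put
    \[ \phi_{v,n} = \kappa_{v,-n} - \kappa_{v,n}, \qquad
        \Phi_n = \prod_{v \in S} \lambda(\phi_{v,n}) . \]
    The operators $\Phi_n$ are uniformly bounded, commute with $\rho$, and converge strongly
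    to the identity. So for each continuous cocycle $c$, the cocycles $\Phi_n c$ converge
    to $c$ uniformly on compact sets. It remains to show that each $\Phi_n c$ is a coboundary.

    \emph{Finding the gap.}
    Fix $n$. The Fourier transform of $\phi_{v,n}$ has compact support that avoids $0$.
    So for a large $m$, we have $\phi_{v,m} * \phi_{v,n} = \phi_{v,n}$ for all $v$.
    Thus $\Phi_n c$ takes values in the closed $\rho$-invariant subspace
    \[ E = \{ f \in L^p(G) : \lambda(\phi_{v,m})f = f \text{ for all } v \in S \} . \]
    Each $\phi_{v,m}$ has integral zero, and large balls in $K_v$ are F\o lner sets.
    Hence there is a radius $R_0$ such that $\|\beta * \phi_{v,m}\|_1 \leq 1/2$ whenever
    $\beta$ is the uniform probability measure on a ball about $0$ in $K_v$ of radius at
    least $R_0$. Let $\mu$ be the product over $v$ of these measures with radius $R_0$.

    Given a coset $Vg$, choose $v$ with $|\chi_v(g)|_v \geq 1$. Then $\chi(g)_*\mu$ is a product
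    of probability measures, and its $v$-th factor is such a $\beta$.
    For $f \in E$, we have $\lambda(\beta)f = \lambda(\beta * \phi_{v,m})f$.
    By \eqref{eq:leftright}, the norm of $\rho(\mu)f$ on $Vg$ is therefore at most half the
    norm of $f$ on $Vg$. Summing over cosets gives $\|\rho(\mu)|_E\| \leq 1/2$,
    and Lemma \ref{lem:gap} shows that $\Phi_n c$ is a coboundary.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:vanishing} and Corollary \ref{cor:amenable}}

The group $\Gamma$ of Theorem \ref{thm:vanishing} is quasi-isometric to the group $G$ of
Lemma \ref{lem:envelope}. The theorem therefore follows from Proposition \ref{prop:lc}
and quasi-isometry invariance.

In case (i) of the corollary, pass to the torsion-free solvable subgroup, and let $A$ be the
last nontrivial term of its derived series. Then Theorem \ref{thm:vanishing} applies.
Case (ii) is contained in case (i). So is case (iii), since an elementary amenable group
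of type $FP_\infty$ has a finite index subgroup that is finitely generated, torsion-free,
and solvable of finite rank (see \cite[Thm.~1.1]{kmn}). \qed

\section{Related work} \label{sec:related}

\paragraph{Vanishing in degree one.}
Pansu studied the first $L^p$-cohomology of homogeneous spaces in \cite{pansu}.
Tessera \cite{tessera} proved reduced vanishing in degree $1$ for a class of amenable groups
that includes the polycyclic ones. Cornulier and Tessera \cite{ct} treated solvable groups of
finite rank, with more general coefficients. Corollary \ref{cor:amenable} is thus new only in
degrees above $1$. Gournay \cite{gournay} proved vanishing in degree $1$ for all amenable groups
when $p \leq 2$, and for Liouville groups for all $p$. For degree $1$ results that use normal
subgroups, see Bourdon, Martin, and Valette \cite{bmv}.

\paragraph{Vanishing in higher degrees.}
The argument for central elements is due to Gromov \cite{gromov}. It was extended by
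Kappos \cite{kappos} and, for weakly almost periodic coefficients, by Bader, Rosendal,
and Sauer \cite{brs}. Lemma \ref{lem:gap} combines that argument with the Hochschild--Serre
double complex, whose use in $L^p$-cohomology we take from \cite{br}.
Embedding a solvable group in a group over local fields is a device used by
Shalom \cite{shalom} and in \cite{ct}. The additional step here is to cut off frequencies with
the \emph{left} action of the fiber, which preserves cocycles for the right action.

\paragraph{Non-vanishing.}
Detecting a reduced class by pairing it with a cycle of the conjugate exponent is a standard
method; see \cite[Ch.~8]{gromov} and \cite{pansu}. The functions $W_H$ are the Knapp wave
packets of Fourier restriction theory, and \eqref{eq:measure} is the estimate behind the
convergence half of Khinchin's theorem on Diophantine approximation.
We know of no earlier finitely generated group that has an infinite amenable normal subgroup
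and nonzero reduced $\ell^p$-cohomology for some $1<p<\infty$.

\end{document}
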